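\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Averages of traces and zeros of odd order of $L$-functions of degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use Gaussian averages of traces to count zeros of odd order of $L$-functions. Booker proved that the $L$-function of a cuspidal automorphic representation of $GL_3$ over $\mathbb Q$ has infinitely many such zeros. We show unconditionally that at least $T^{1-\varepsilon}$ of them have ordinates in $[T,2T]$, and on the Riemann Hypothesis that they form a positive proportion of all zeros. We also show that a real linear combination of degree three $L$-functions with a common functional equation has a positive proportion of its zeros on the critical line, assuming only the Riemann Hypothesis for the summands. Behind these results is a rigidity property: trace averages that stay Gaussian past half the matrix size must have the variance given by Haar measure.
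\end{abstract}
\maketitle

\section{Introduction}

In 1942 Selberg \cite{Sel} proved that a positive proportion of the zeros of the Riemann zeta function have odd order and lie on the critical line. Hafner \cite{Haf} carried this over to $L$-functions of holomorphic cusp forms, which have degree two. Such zeros are the sign changes of Hardy's function, and counting them is a first step towards the conjecture that almost all zeros of a primitive $L$-function are simple. Both proofs rest on mollified second moments. These are not available for a primitive $L$-function of degree three, and there it is hard to rule out that nearly every zero is double, even on the Riemann Hypothesis (RH).

On RH, the pair correlation computed by Rudnick and Sarnak \cite{RS} bounds the average multiplicity in degree three by $28/9$, which leaves room for all zeros to be double. Gon\c calves, de Laat and Leijenhorst \cite{GLL} use higher correlations to bound the proportion of zeros of large multiplicity. The result closest to ours is due to Booker \cite{Boo}, who proved that a cuspidal $L$-function of degree three has infinitely many zeros of odd order. His idea, which we keep, is that otherwise its square root would behave like an $L$-function of degree $3/2$. He excludes this with a classification theorem built on the work of Kaczorowski and Perelli on the Selberg class (see \cite{KP}). That argument tolerates finitely many exceptional zeros, and we know of no quantitative lower bound in the literature, with or without RH.

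Sign changes also control the zeros of linear combinations of $L$-functions, for which RH is in general false. Bombieri and Hejhal \cite{BH} showed that almost all zeros of such a combination lie on the critical line, assuming RH for the summands together with a hypothesis on the spacing of their zeros. A positive proportion is known without hypotheses in degree one, by work of Selberg, and for certain combinations of degree two \cite{Rez}; see \cite{Lam} for recent work in degree one. In degree three we know of no such result that assumes only RH.

Averages of traces are also studied in the paper of Bendel, Cahill, Conrey, Harrison Barraclough, Irfan, Snaith and Tyulenev \cite{BCC}. They treat the logarithmic derivative of a characteristic polynomial as the generating function of its traces, and sort the terms of the Ratios Theorem by their number of swaps. The coefficients of low degree then come from the zero-swap term alone. We follow their terminology. In our argument, trace averages of low degree determine the low part of the spectrum of any power of the characteristic polynomial, including its square root. If the square root is again a polynomial, its functional equation reflects that spectrum about the midpoint. When the zero-swap range passes the midpoint the two descriptions overlap, and they disagree.

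There are three main results about $L$-functions. Theorem \ref{thm:uncond} gives $T^{1-\varepsilon}$ zeros of odd order in degree three, unconditionally. Theorem \ref{thm:RH} and Corollary \ref{cor:RH} give $\gg T\log T$ such zeros on RH, which is the right order of magnitude. Theorem \ref{thm:comb} treats linear combinations, among them ideal class zeta functions of cubic fields. The last two rest on Theorem \ref{thm:process}, a rigidity theorem for point processes. We do not produce simple zeros, the proportions are not explicit, and for zeros of odd order the method stops just short of degree four.

\section{Zero-swap terms and matrices with repeated eigenvalues}

The argument is easiest to see for matrices. For an $N\times N$ unitary matrix $U$ put $\Lambda_U(s)=\det(I-sU)=\sum_kc_ks^k$. For $|s|<1$,
\begin{equation}\label{eq:gen}
-s\frac{\Lambda_U'}{\Lambda_U}(s)=\sum_{j\ge1}s^j\Tr U^j,\qquad
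\Lambda_U(s)=\exp\Big(-\sum_{j\ge1}\frac{s^j}{j}\Tr U^j\Big).
\end{equation}
Under Haar measure, an $\ell$-swap term contributes to an average of traces only when the exponents on each side add up to at least $\ell(N+1)$; see \cite[Section 7]{BCC}. The zero-swap term is the case $v=1$ of
\begin{equation}\label{eq:zeroswap}
\E\prod_{i=1}^m\Tr U^{\alpha_i}\prod_{j=1}^n\overline{\Tr U^{\beta_j}}
=\delta(m=n)\sum_{\sigma\in S_n}\prod_{i=1}^n v\,\alpha_i\,\delta(\alpha_i=\beta_{\sigma(i)}),
\end{equation}
where $\delta(\cdot)$ is $1$ if its condition holds and $0$ otherwise. For exponents adding up to at most $N$ this is the formula of Diaconis and Shahshahani \cite{DS}.

\begin{proposition}\label{prop:matrix}
Let $U$ be a random $N\times N$ unitary matrix with any distribution, and let $v>0$. If \eqref{eq:zeroswap} holds whenever $\sum\alpha_i=\sum\beta_j\le\lfloor N/2\rfloor+1$, then $v=1$.
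\end{proposition}

\begin{proof}
By \eqref{eq:gen}, $c_k$ is a polynomial in the traces in which the exponents of every monomial add up to $k$. So for $k\le\lfloor N/2\rfloor+1$, the average $\E|c_k|^2$ is the coefficient of $x^k$ in $\exp(v\sum_jx^j/j)=(1-x)^{-v}$. This coefficient is $v(v+1)\cdots(v+k-1)/k!$, which is strictly monotone in $k$ unless $v=1$. Unitarity gives $|c_k|=|c_{N-k}|$, and we take $k=\lfloor N/2\rfloor+1$.
\end{proof}

Suppose that every eigenvalue of a random unitary matrix has even multiplicity. Its traces are twice those of a matrix of half the size, and halving the traces turns $v=1$ into $v=1/4$. Hence the formula of Diaconis and Shahshahani must fail once the exponents add up to a little more than a quarter of the original size. An $L$-function of degree $d$ at height $T$ corresponds to a matrix of size $d\log T$, and its zero-swap range has length $\log T$. We therefore expect a contradiction when $d<4$.

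\section{The logarithmic derivative of an automorphic $L$-function}

Throughout, $\pi$ is a unitary cuspidal automorphic representation of $GL_d(\mathbb A_{\mathbb Q})$, and $d$ is its degree. Implied constants may depend on the representations and on other fixed parameters. We write
\[
L(s,\pi)=\prod_p\prod_{j=1}^d\big(1-\alpha_j(p)p^{-s}\big)^{-1},\qquad
-\frac{L'}{L}(s,\pi)=\sum_{n}\frac{\Lambda(n)a_\pi(n)}{n^s}.
\]
We need the following facts; see \cite[Section 2 and Appendix]{RS} and \cite[Chapter 5]{IK}.

\begin{enumerate}
\item[(A)] The function $\xi(s)=q^{s/2}L(s,\pi)\prod_j\Gamma_{\R}(s+\mu_j)$, where $\re\mu_j>-1/2$, is entire of order one, apart from two possible poles when $d=1$. It satisfies $\xi(s)=\epsilon\,\overline{\xi(1-\bar s)}$ with $|\epsilon|=1$. It has $\sim\frac d{2\pi}T\log T$ zeros with ordinates in $[T,2T]$, and $O(\log(2+|t|))$ with ordinates in $[t,t+1]$. The function $L(s,\pi)$ grows polynomially in vertical strips, and $L(\frac12+it,\pi)\ll t^{d/4+\varepsilon}$ for large $t$.
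\item[(B)] There is $\delta_0>0$ such that $|\alpha_j(p)|\le p^{1/2-\delta_0}$ for all $j$ and $p$.
\item[(C)] The series $\sum_n\Lambda(n)a_\pi(n)\overline{a_{\pi'}(n)}n^{-s}$ converges absolutely for $\re s>1$. After $\delta(\pi\cong\pi')/(s-1)$ is subtracted, it is holomorphic near $s=1$. This is Rankin--Selberg theory \cite{JS,Sha}, with (B) used at the ramified primes.
\item[(D)] We have $\sum_p\sum_{k\ge2}k|a_\pi(p^k)|^2(\log p)^2p^{-k}<\infty$. Given (B), this is Hypothesis H. It is proved in \cite{RS} for $d\le3$, which covers all our results on degree three, and by Jiang \cite{Jia} in general.
\end{enumerate}

By (A), Hardy's function $Z(t)=e^{i\vartheta(t)}L(\frac12+it,\pi)$ is real for a smooth real phase $\vartheta$. Stirling's formula gives $\vartheta'(t)=\frac d2\log t+O(1)$ and $\vartheta''(t)\ll1/t$ for large $t$.

Differentiate the series in (C) and remove the higher prime powers by (D). Karamata's theorem, applied to $|a_\pi(p)|^2$ and to $|a_\pi(p)+i^ka_{\pi'}(p)|^2$, then gives
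\begin{equation}\label{eq:orth}
\sum_{p\le x}\frac{a_\pi(p)\overline{a_{\pi'}(p)}(\log p)^2}{p}=\Big(\frac{\delta(\pi\cong\pi')}2+o(1)\Big)(\log x)^2 .
\end{equation}

The zero-swap range enters through the mean value theorem of Montgomery and Vaughan \cite{MV}:
\begin{equation}\label{eq:MV}
\frac1T\int_T^{2T}\sum_{m\le M}x_mm^{-it}\,\overline{\sum_{n\le N}y_nn^{-it}}\,dt
=\sum_nx_n\overline{y_n}+O\Big(\frac{\sqrt{MN}}T\|x\|_{\ell^2}\|y\|_{\ell^2}\Big).
\end{equation}

\section{Zeros of odd order in degree three}

\begin{theorem}\label{thm:uncond}
Let $\pi$ have degree three and let $\varepsilon>0$. For all large $T$, the function $L(s,\pi)$ has at least $T^{1-\varepsilon}$ distinct zeros of odd order with $T\le\im s\le2T$.
\end{theorem}

The proof follows Proposition \ref{prop:matrix} and occupies the three subsections below. In this section $\|\cdot\|_p$ is the $L^p$ norm for the uniform probability measure on $[T,2T]$.

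\subsection{Zero-swap terms}

Define the square root by its Euler product,
\[
\mathcal F(s)=\prod_p\prod_{j=1}^3\big(1-\alpha_j(p)p^{-s}\big)^{-1/2}=\sum_n\frac{b(n)}{n^s}.
\]
Then $b(p)=a_\pi(p)/2$ and $|b(p^k)|\le(k+1)M_p^k$, where $M_p=\max_j|\alpha_j(p)|$. At an unramified prime, unitarity shows that the $\alpha_j(p)$ are the roots of $x^3-a_\pi(p)x^2+\omega\overline{a_\pi(p)}x-\omega$ with $|\omega|=1$. Hence $M_p\ll1+|a_\pi(p)|$. By (B) and (C),
\[
\sum_p\Big(\frac{|b(p)|^4}{p^2}+\sum_{k\ge2}\frac{|b(p^k)|^2}{p^k}\Big)\ll\sum_p\frac{M_p^4}{p^2}\ll\sum_p\frac{1+|a_\pi(p)|^2}{p^{1+2\delta_0}}<\infty .
\]
Also, (C) and (D) show that $\sum_p|a_\pi(p)|^2p^{-s}+\log(s-1)$ has a finite limit as $s\to1^+$. Therefore
\[
\sum_n|b(n)|^2n^{-s}\sim C(s-1)^{-1/4}\qquad(s\to1^+)
\]
with $C>0$. In particular the series for $\mathcal F$ converges absolutely for $\re s>1$, and $\sum_{n\le x}|b(n)|^2/n\ll(\log x)^{1/4}$.

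For real $f\in C_c^\infty((0,1))$ put
\[
S_f(t)=\sum_n\frac{b(n)}{n^{1/2+it}}f\Big(\frac{\log n}{\log T}\Big).
\]
By \eqref{eq:MV} and the continuity theorem for Laplace transforms \cite[XIII.1]{Fel},
\begin{equation}\label{eq:meansq}
\|S_f\|_2^2=\Big(\frac{C}{\Gamma(1/4)}\int f(u)^2u^{-3/4}\,du+o(1)\Big)(\log T)^{1/4}.
\end{equation}
This is the counterpart of the formula for $\E|c_k|^2$ with $v=1/4$.

\subsection{The reflection}

Fix $0<\eta<1/8$ and a non-zero $f$ supported in $(\frac12+\eta,\frac12+2\eta)$. Let $H=T^\eta$. Call $t$ \emph{good} if $[t-H,t+H]$ lies in $[T,2T]$ and contains no ordinate of a zero of odd order. Call the other points of $[T,2T]$ \emph{bad}.

\begin{lemma}\label{lem:reflect}
Let $f_t(u)=f(\vartheta'(t)/\log T-u)$. Uniformly for good $t$, we have $|S_f(t)|=|S_{f_t}(t)|+o(1)$.
\end{lemma}

\begin{proof}
Since $t$ is good, $\mathcal F$ continues analytically to a neighbourhood of the strip $|\im s-t|\le H$, with $\mathcal F^2=L(\cdot,\pi)$. In this strip it is $O(T^{O(1)})$ for $\re s\ge1/2$, and $O(T^{1/2})$ on the critical line.

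Put $K_f(w)=\int f(x/\log T)e^{xw}\,dx$. For $0\le\re w\le1$ and every $A$, integration by parts gives
\[
K_f(w)\ll_AT^{\re w}(\log T)(1+|w|\log T)^{-A}.
\]
By Mellin inversion, $S_f(t)$ is $\frac1{2\pi i}$ times the integral of $\mathcal F(\frac12+it+w)K_f(w)$ along $\re w=1$. We truncate at $|\im w|=H$ and move to $\re w=0$. This gives
\begin{equation}\label{eq:mellin}
S_f(t)=\frac1{2\pi}\int_{-H}^H\mathcal F(\tfrac12+it+iy)K_f(iy)\,dy+O(T^{-1}).
\end{equation}
Because $\vartheta'(t)/\log T=\frac32+O(1/\log T)$, the functions $f_t$ are supported in $(0,1)$ and have uniformly bounded derivatives. So \eqref{eq:mellin} holds for them too.

The square of $e^{i\vartheta(t+y)/2}\mathcal F(\frac12+it+iy)$ is $Z(t+y)$, which is real and does not change sign for $|y|\le H$. Expanding $\vartheta$ to first order, we get
\[
\mathcal F(\tfrac12+it+iy)=\omega\,e^{-iy\vartheta'(t)/2}G(y)+O(H^2T^{-1/2}),
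\]
where $G$ is real and $\omega$ is a constant of modulus one. The error contributes $o(1)$ to \eqref{eq:mellin}. Finally, $K_{f_t}(iy)=e^{iy\vartheta'(t)}\overline{K_f(iy)}$. Hence the integrals of $e^{-iy\vartheta'(t)/2}G(y)$ against $K_f(iy)$ and against $K_{f_t}(iy)$ are complex conjugates.
\end{proof}

\subsection{Counting the zeros}

Let $f^*(u)=f(\frac32-u)$, which is supported in $(1-2\eta,1-\eta)$. Then $f_t$ is a translate of $f^*$ by at most $B/\log T$, for a constant $B$. Writing $g_\tau(u)=(f^*)'(u-\tau)$, we have
\[
|S_{f_t}(t)-S_{f^*}(t)|\le\int_{|\tau|\le B/\log T}|S_{g_\tau}(t)|\,d\tau .
\]
By \eqref{eq:MV} and Minkowski's inequality, the right side has $L^2$ norm $O((\log T)^{-7/8})$. Lemma \ref{lem:reflect} now gives
\[
\|S_f\mathbf 1_{\rm good}\|_2\le\|S_{f^*}\|_2+o(1).
\]
On the support of $f$ we have $u<\frac32-u$, so $\int f^2u^{-3/4}\,du>\int(f^*)^2u^{-3/4}\,du$. It follows from \eqref{eq:meansq} that
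\begin{equation}\label{eq:badmass}
\|S_f\mathbf 1_{\rm bad}\|_2^2\gg(\log T)^{1/4}.
\end{equation}

The Dirichlet polynomial $S_f^2$ has length at most $T^{1+4\eta}$. By the Cauchy--Schwarz inequality and the divisor bound, the squared moduli of its coefficients add up to $O(T^\eta)$. So \eqref{eq:MV} gives $\|S_f\|_4^4\ll T^{5\eta}$. With \eqref{eq:badmass} and Cauchy--Schwarz, this shows that the bad set has measure $\gg T^{1-5\eta}$. If there are $n$ zeros of odd order with ordinates in $[T,2T]$, then that measure is at most $2H(n+1)$. Hence $n\gg T^{1-6\eta}$, and Theorem \ref{thm:uncond} follows on taking $\eta$ small. \qed

\section{Point processes with Gaussian trace averages}

To obtain a positive proportion we must work on the scale of the mean spacing. By a \emph{point process} we mean a random locally finite measure $\Xi$ on $\R$ that gives every bounded Borel set a non-negative integer mass. Points may be repeated. We write $e(x)=e^{2\pi ix}$ and $\widehat F(u)=\int F(x)e(-ux)\,dx$.

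Borrowing a term of Hughes and Rudnick \cite{HR}, we call $\Xi$ \emph{mock-Gaussian with parameters $(D,v)$} if it is stationary, $\Xi([0,1])$ has moments of all orders, and the statistics $\Xi^\circ(F)=\int F\,d\Xi-D\int F\,dx$ satisfy
\begin{equation}\label{eq:mock}
\E\prod_{i=1}^n\Xi^\circ(F_i)=\sum_{\text{pairings of }\{1,\dots,n\}}\ \prod_{\{i,j\}}v\int|u|\widehat F_i(u)\widehat F_j(-u)\,du .
\end{equation}
This is required for all $n\ge1$ and all Schwartz functions with $\supp\widehat F_i\subset[-\theta_i,\theta_i]$ and $\sum\theta_i<2$. It is the continuous form of \eqref{eq:zeroswap}.

\begin{theorem}\label{thm:process}
If a point process is mock-Gaussian with parameters $(D,v)$, where $v>0$ and $D<2$, then $v=1$ and $D\ge1$.
\end{theorem}

The theorem is sharp. The sine process of any intensity $D\ge1$ is mock-Gaussian with $v=1$ \cite{Sos,HR}, and the union of two independent copies of intensity one has $D=v=2$.

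The proof occupies the rest of this section. The case $n=1$ of \eqref{eq:mock} says that $D$ is the intensity. Since $v>0$, the process is not almost surely empty, so $D>0$.

\subsection{Points in long intervals}

Let $P_R(x)=R/(\pi(x^2+R^2))$ and $A_R(t)=\int P_R(x-t)\,d\Xi(x)$, and put $A_R=A_R(0)$. The next lemma is close to the tail bounds of Rodgers \cite{Rod}.

\begin{lemma}\label{lem:tail}
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there is $c>0$ such that $\PP(|A_R-D|>\varepsilon)\le e^{-cR\log R}$ for all large $R$.
\item[(ii)] For every $\lambda>0$ there is $C_\lambda$ such that $\E e^{\lambda RA_R}\le e^{C_\lambda R}$ for all $R\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a Schwartz function $k\ge0$ with $\int k=1$ and $\supp\widehat k\subset[-1,1]$, and let $k_a(x)=ak(ax)$. Since $|P_1(x-s)/P_1(x)-1|\le|s|+s^2$, we have
\[
P_R*k_{B/R}=(1+O(1/B))P_R
\]
pointwise for $B\ge1$. Let $A'=\int P_R*k_{B/R}\,d\Xi$. For $B$ large in terms of $\varepsilon$, the inequality $|A_R-D|>\varepsilon$ implies $|A'-D|>\varepsilon/2$.

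Now $A'-D$ is an average of translates of $\Xi^\circ(k_{B/R})$. Take $K=\lfloor R/(2B)\rfloor$. Jensen's inequality, stationarity and \eqref{eq:mock} give
\[
\E(A'-D)^{2K}\le(2K-1)!!\,(vB^2/R^2)^K\le(vB/R)^K ,
\]
and (i) follows from Markov's inequality.

For $x\ge1$ we have $P_R\le xP_{xR}$. So for large $x$, uniformly in $R\ge1$,
\[
\PP\big(A_R>(D+1)x\big)\le\PP(A_{xR}>D+1)\le e^{-cxR\log x}.
\]
Summing over integers $x$ gives (ii).
\end{proof}

\subsection{Zero-swap terms}

For $R\ge1$ and $\im z>-R$, define the holomorphic function
\[
W(z)=\prod_{x\in\Xi}\frac{(z-x)(z+2iR-x)}{(z+iR-x)^2}=\prod_{x\in\Xi}\Big(1+\frac{R^2}{(z+iR-x)^2}\Big),
\]
with points repeated according to multiplicity. This is a ratio of two characteristic polynomials over two. The three shifted factors serve only to remove the lowest frequencies. For $\im z\ge-R/2$, the second product and Lemma \ref{lem:tail} give
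\begin{equation}\label{eq:Wbound}
|W(z)|\le\exp\big(4\pi RA_R(\re z)\big),\qquad \E|W(z)|^4\le e^{O(R)}.
\end{equation}
By Cauchy's estimate, $W$ is mean-square differentiable on $\R$. It is also stationary, so
\[
\E\,W(t)\overline{W(0)}=\int e(ut)\,d\mu_R(u)
\]
for a finite positive measure $\mu_R$ with finite second moment. Let $M_R=\E|W(0)|^2$ be its total mass.

The zero-swap prediction for $\mu_R$ is the measure
\[
\nu_R=\sum_{n\ge0}\frac{\kappa_R^{*n}}{n!},\qquad d\kappa_R(u)=v\,(1-e^{-2\pi Ru})^4\,\mathbf 1_{u>0}\,\frac{du}u ,
\]
whose term $n=0$ is the unit mass at the origin. With $\lambda=2\pi R$, Frullani's integral gives, for fixed $s>0$,
\[
\int e^{-su}\,d\nu_R(u)=\Big(\frac{(s+\lambda)^4(s+3\lambda)^4}{s(s+2\lambda)^6(s+4\lambda)}\Big)^v\sim\Big(\frac{81\lambda}{256s}\Big)^v\qquad(R\to\infty).
\]
By the continuity theorem for Laplace transforms, there is $C_v>0$ such that
\begin{equation}\label{eq:vague}
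R^{-v}\nu_R\longrightarrow C_v\,u^{v-1}\mathbf 1_{u>0}\,du\qquad\text{vaguely.}
\end{equation}

\begin{lemma}\label{lem:zeroswap}
The measures $\mu_R$ and $\nu_R$ agree on $(-\infty,1)$.
\end{lemma}

\begin{proof}
Fix $y>0$ and $f\in C_c^\infty((-\infty,1))$. For a function $g$ on $(0,\infty)$, extended by zero, write $X_g(t)=\int\widehat g(x-t)\,d\Xi(x)$. By Frullani's integral,
\[
W(t+iy)=\exp X_g(t),\qquad g(u)=-e^{-2\pi yu}(1-e^{-2\pi Ru})^2/u .
\]
This $g$ is continuous on $\R$ and $g'$ has bounded variation, so $\widehat g(x)\ll(1+x^2)^{-1}$. By Lemma \ref{lem:tail}(ii), $|X_g(t)|$ has all exponential moments, and the exponential series converges in $L^2$. We claim that
\begin{equation}\label{eq:claim}
\int\widehat f(t)\,\E\,X_g(t)^m\overline{X_g(0)}^{\,n}\,dt=\delta(m=n)\,n!\int\widehat f(t)\Big(v\int u|g(u)|^2e(ut)\,du\Big)^ndt .
\end{equation}

Cut $g$ off smoothly at the scales $1/j$ and $j$. The resulting functions $g_j$ tend to $g$ in $L^1$. Because $g(u)=O(u)$ near zero, $\|g_j''\|_1$ stays bounded. So $\widehat{g_j}\to\widehat g$ pointwise, with $\widehat{g_j}(x)\ll(1+x^2)^{-1}$ uniformly in $j$. By dominated convergence it is enough to prove \eqref{eq:claim} for $g\in C_c^\infty((0,\infty))$. In that case $X_g(t)=\Xi^\circ(\widehat g(\cdot-t))$.

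Choose $\tau>0$ with $\supp f\subset(-\infty,1-(m+n)\tau)$. Split $g$ into smooth pieces supported in subintervals of $(0,\infty)$ of length $\tau$, and expand both sides of \eqref{eq:claim}. It remains to compare the integrals against $\widehat f$ of
\[
\Phi(t)=\E\prod_{i=1}^mX_{h_i}(t)\prod_{j=1}^n\overline{X_{k_j}(0)},\qquad
\Psi(t)=\delta(m=n)\sum_{\sigma\in S_n}\prod_{i=1}^nv\int u\,h_i(u)\overline{k_{\sigma(i)}(u)}e(ut)\,du,
\]
where $\supp h_i\subset[a_i,a_i+\tau]$ and $\supp k_j\subset[b_j,b_j+\tau]$.

If $\sum(a_i+\tau)<1$ and $\sum(b_j+\tau)<1$, then $\Phi=\Psi$ by \eqref{eq:mock}. Suppose that $\sum(a_i+\tau)\ge1$. Then for all $x_1,\dots,x_m$,
\[
\int\widehat f(t)\prod_i\widehat{h_i}(x_i-t)\,dt=\int f(u_1+\dots+u_m)\prod_ih_i(u_i)e(-u_ix_i)\,du_i=0 .
\]
So the integral of $\Phi$ against $\widehat f$ vanishes, and that of $\Psi$ vanishes for the same reason. If $\sum(b_j+\tau)\ge1$, we use stationarity to move $t$ into the conjugated factors and argue in the same way. This proves \eqref{eq:claim}.

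Divide \eqref{eq:claim} by $m!\,n!$ and sum. We obtain
\[
\int\widehat f(t)\,\E\,W(t+iy)\overline{W(iy)}\,dt=\int f(u)e^{-4\pi yu}\,d\nu_R(u).
\]
Letting $y\to0$, with \eqref{eq:Wbound} for domination, gives $\int f\,d\mu_R=\int f\,d\nu_R$.
\end{proof}

\subsection{The reflection}

The next lemma takes the place of the identity $|c_k|=|c_{N-k}|$. It is where we use that the multiplicities are integers.

\begin{lemma}\label{lem:symm}
Let $\varphi$ be a smooth odd function whose derivative has compact support. Then $\int\varphi(u-D/2)\,d\mu_R(u)=o(M_R)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
For real $t\notin\Xi$ we have
\[
\im\frac{W'}W(t)=2\pi A_R(t)-\pi A_{2R}(t)=:\pi D+J(t).
\]
So the function $W(t)\exp(-i\pi Dt-i\int_0^tJ)$ has constant argument between consecutive points of $\Xi$. It is real-analytic on all of $\R$, so its values lie on a single line through the origin. Hence
\[
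\big|\im\big(e^{-i\pi Dt}W(t)\overline{W(0)}\big)\big|\le|W(t)W(0)|\,\Big|\int_0^tJ(s)\,ds\Big| .
\]
For any $\varepsilon>0$, H\"older's inequality, \eqref{eq:Wbound} and Lemma \ref{lem:tail} give
\[
\E|W(t)W(0)J(s)|\le\varepsilon M_R+e^{O(R)}\,\PP(|J(0)|>\varepsilon)^{1/4}=\varepsilon M_R+o(1),
\]
uniformly in $s$ and $t$. Also $M_R\ge\mu_R(\{0\})=1$, by Lemma \ref{lem:zeroswap}. Therefore
\[
\Big|\int\sin\big(2\pi(u-D/2)t\big)\,d\mu_R(u)\Big|\le|t|\cdot o(M_R),
\]
uniformly in $t$. Now use
\[
\varphi(y)=\int\widehat{\varphi'}(t)\,\frac{\sin2\pi yt}{2\pi t}\,dt .
\]
Fubini's theorem applies because $\mu_R$ has a finite first moment.
\end{proof}

\subsection{Proof of Theorem \ref{thm:process}}

Choose $\tau>0$ with $D/2+\tau<1$. Take $\varphi$ odd, non-decreasing and equal to $1$ on $[\tau,\infty)$. Lemma \ref{lem:symm} gives
\[
M_R\le2\mu_R\big((-\infty,D/2+\tau]\big)+o(M_R).
\]
By Lemma \ref{lem:zeroswap} and \eqref{eq:vague}, it follows that $M_R\ll R^v$.

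Now let $\varphi$ be any smooth odd function with compact support in $(D/2-1,1-D/2)$. The same three results give
\[
\int_0^\infty\varphi(u-D/2)\,u^{v-1}\,du=0 .
\]
So on the interval $(D-1,1)$, the function $u^{v-1}\mathbf 1_{u>0}$ is invariant under $u\mapsto D-u$, almost everywhere. If $D<1$ this is impossible, since the function vanishes on $(D-1,0)$ and not on $(D,1)$. If $D\ge1$ it forces $v=1$. \qed

\section{A positive proportion of zeros on the Riemann Hypothesis}

In this section $\pi_1,\dots,\pi_r$ are pairwise non-isomorphic, of degrees $d_1,\dots,d_r$, and we assume RH for each $L(s,\pi_j)$. Let $m_j(\gamma)$ be the order of vanishing of $L(s,\pi_j)$ at $\frac12+i\gamma$.

\begin{theorem}\label{thm:RH}
Let $e_1,\dots,e_r$ be real and not all zero, and put $D=\sum e_jd_j$ and $v=\sum e_j^2$. Suppose that $D<2$, and that either $v\ne1$ or $D<1$. Then for all large $T$ there are $\gg T\log T$ numbers $\gamma\in[T,2T]$ for which $\sum e_jm_j(\gamma)$ is not a non-negative integer.
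\end{theorem}

\begin{corollary}\label{cor:RH}
Assume RH for the $L$-functions involved, and let $T$ be large.
\begin{enumerate}
\item[(i)] If $\pi$ has degree three, then $L(s,\pi)$ has $\gg T\log T$ zeros of odd order with ordinates in $[T,2T]$.
\item[(ii)] If $\pi$ has degree $d$, and $k\ge2$ is an integer with $2k>d$, then $L(s,\pi)$ has $\gg T\log T$ zeros in that range whose order is not divisible by $k$.
\item[(iii)] If $\pi\not\cong\pi'$ have degrees $d\le d'+1$, then $L(s,\pi)/L(s,\pi')$ has $\gg T\log T$ poles in that range.
\end{enumerate}
\end{corollary}

These are the cases $e_1=1/2$, $e_1=1/k$ and $(e_1,e_2)=(1,-1)$ of the theorem. In (iii), Booker \cite{Boo} showed unconditionally that there are infinitely many poles. For $d=d'$, the bound $\gg T\log T$ goes back to Bombieri and Perelli \cite{BP}, under a density hypothesis.

\subsection{The limiting processes}

Let $t$ be uniformly distributed on $[T,2T]$. Let $\Xi_T^j$ have a point at $(\gamma-t)\log T/2\pi$ for each non-trivial zero $\frac12+i\gamma$ of $L(s,\pi_j)$, counted with multiplicity. For use in Section \ref{sec:comb} we also keep track of
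\[
Y_T^j=\frac1{\sqrt{\log\log T}}\re\sum_{p\le T_0}\frac{a_{\pi_j}(p)}{p^{1/2+it}},\qquad T_0=T^{1/\log\log T}.
\]
The next proposition is a version of the moment computations in \cite{RS}. Passing to limiting point processes in this way is a familiar device; see \cite{AR}.

\begin{proposition}\label{prop:limit}
Every sequence $T\to\infty$ has a subsequence along which $(\Xi_T^j,Y_T^j)_{j\le r}$ converges in law, with the vague topology on measures. In the limit $(\Xi^j,Y^j)_{j\le r}$, the $Y^j$ are independent centred Gaussians of variance $1/2$.

Let $B$ be any event of positive probability determined by the $Y^j$. Conditionally on $B$, the $\Xi^j$ are jointly stationary point processes and each $\Xi^j([0,1])$ has all moments. Moreover, for all real $e_j$, the signed measure $\sum e_j\Xi^j$ then satisfies \eqref{eq:mock} with $D=\sum e_jd_j$ and $v=\sum e_j^2$.
\end{proposition}

\begin{proof}
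Let $F$ be a Schwartz function with $\widehat F$ compactly supported. The explicit formula \cite[Proposition 2.1]{RS} and Stirling's formula give
\begin{equation}\label{eq:explicit}
\int F\,d\Xi_T^j=d_j\int F\,dx-Q_T^j(F)+O\Big(\frac1{\log T}\Big),
\end{equation}
uniformly in $t$, where
\[
Q_T^j(F)=\frac1{\log T}\sum_n\frac{\Lambda(n)}{\sqrt n}\Big(a_{\pi_j}(n)n^{-it}\widehat F\Big(\frac{\log n}{\log T}\Big)+\overline{a_{\pi_j}(n)}\,n^{it}\widehat F\Big(-\frac{\log n}{\log T}\Big)\Big).
\]

Consider first the model in which the numbers $p^{-it}$ are replaced by independent uniform points of the unit circle. Each $Q_T^j(F)$ and each $Y_T^j$ becomes a sum over primes of independent centred terms. By (B) these terms are uniformly $o(1)$. By \eqref{eq:orth} and (D), their variances have a bounded sum. So all moments are bounded, and all joint cumulants of order at least three tend to zero. The same bounds hold separately for the parts involving $n^{-it}$ and $n^{it}$. By \eqref{eq:orth}, (D) and partial summation, the second moments in the model satisfy
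\begin{gather*}
\E\,Q_T^i(F)Q_T^j(G)\to\delta(i=j)\int|u|\widehat F(u)\widehat G(-u)\,du,\\
\E\,Y_T^iY_T^j\to\tfrac12\delta(i=j),\qquad \E\,Y_T^iQ_T^j(F)\ll\frac{\log T_0}{\log T}\to0 .
\end{gather*}

Now take a product of any fixed number of the $Y_T^j$ and of factors $Q_T^{j_i}(F_i)$ with $\sum\theta_i<2$. It expands into a bounded number of terms of the form \eqref{eq:MV}, with $MN\le T^{\sum\theta_i+o(1)}$. The $\ell^2$ norms there are $L^2$ norms in the model, so they are bounded. Hence the mean over $t$ differs by $o(1)$ from the mean in the model, and it tends to the Gaussian value.

For a given $K$, choose $F\ge\mathbf 1_{[0,1]}$ with $\supp\widehat F\subset[-\frac1{2K},\frac1{2K}]$. Then \eqref{eq:explicit} shows that $\Xi_T^j([0,1])$ has a bounded $2K$th moment. For $|n|\le\sqrt T$ the same holds uniformly for $\Xi_T^j([n,n+1])$. Indeed, the required shift changes the law of $t$ by $O(T^{-1/2})$ in total variation, and the count is always $O(\log T)$. For $|n|>\sqrt T$ the count is $O(|n|)$.

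This gives tightness. It also shows that for Schwartz $F$ the variable $\int F\,d\Xi_T^j$ has bounded moments, and that distant points contribute uniformly little to it. So the errors in \eqref{eq:explicit} do not affect the limits of products, and joint moments converge to those of any subsequential limit.

Thus the $Y^j$ are independent Gaussians. For every polynomial $q$, the mean of $q(Y)$ times the product on the left of \eqref{eq:mock} equals $\E\,q(Y)$ times the right side. Polynomials are dense in $L^2$ of a Gaussian measure, so we may replace $q(Y)$ by $\mathbf 1_B$.

Finally, shifting $t$ by $2\pi x/\log T$, with $x$ fixed, translates each $\Xi_T^j$. It changes the law of $t$ by $o(1)$ in total variation. By \eqref{eq:MV} and \eqref{eq:orth}, it changes $Y_T^j$ by $o(1)$ in $L^2$. This gives stationarity, also conditionally on $B$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:RH}}

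Call $\gamma$ exceptional if $\sum e_jm_j(\gamma)$ is not a non-negative integer. Suppose that along some sequence of $T$ there are $o(T\log T)$ exceptional $\gamma$ in $[T,2T]$. Pass to a subsequence as in Proposition \ref{prop:limit}.

Fix $a<b$. The probability that an exceptional $\gamma$ gives a point in $(a,b]$ tends to zero. The limits $\Xi^j$ are stationary, so they have no fixed atoms, and the integer vector $(\Xi_T^j((a,b]))_j$ converges in law. Hence, almost surely, $\sum e_j\Xi^j((a,b])$ is a non-negative integer for all rational $a<b$. So $\sum e_j\Xi^j$ is a point process. It is mock-Gaussian with parameters $(D,v)$, which contradicts Theorem \ref{thm:process}. \qed

\section{Linear combinations of $L$-functions of degree three}\label{sec:comb}

By an \emph{$L$-function of degree three} we now mean a product of functions $L(s,\pi)$ whose degrees add up to three. Its Hardy function is the product of theirs.

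\begin{theorem}\label{thm:comb}
Let $L_1,\dots,L_m$ be distinct $L$-functions of degree three that satisfy RH, with Hardy functions $Z_1,\dots,Z_m$. Let $c_1,\dots,c_m$ be non-zero real numbers. Then for all large $T$, the function $\sum c_iZ_i(t)$ changes sign $\gg T\log T$ times in $[T,2T]$.
\end{theorem}

Suppose that the $L_i$ share their conductor and gamma factor, and have root numbers $\epsilon_i$. The theorem then says that $\sum c_i\epsilon_i^{-1/2}L_i(s)$ has $\gg T\log T$ zeros on the critical line with ordinates in $[T,2T]$.

As in \cite{BH}, the proof uses the fact that one summand usually dominates the others. For this we need a standard approximation of Selberg's type.

\begin{lemma}\label{lem:selberg}
Assume RH for $L(s,\pi_j)$ and fix $x\in\R$. Then
\[
\frac{\log|L(\frac12+it+2\pi ix/\log T,\pi_j)|}{\sqrt{\log\log T}}-Y_T^j\longrightarrow0\qquad\text{in probability.}
\]
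\end{lemma}

\begin{proof}
By the last paragraph of the proof of Proposition \ref{prop:limit}, we may take $x=0$. Write $L(s)=L(s,\pi_j)$ and $a=a_{\pi_j}$, and let $s_0=\sigma_0+it$ with $\sigma_0=\frac12+1/\log T$. For $\frac12<\sigma\le\sigma_0$, the Hadamard product gives
\[
\re\frac{L'}L(\sigma+it)=\sum_\gamma\frac{\sigma-1/2}{(\sigma-1/2)^2+(t-\gamma)^2}+O(\log T).
\]
The sum is positive and has mean $O(\log T)$, uniformly in $\sigma$. So $\log|L(\frac12+it)|-\log|L(s_0)|$ is bounded in $L^1$.

Let $y=\sqrt T$. Perron's formula gives, as in \cite[Lemma 1]{Sou},
\[
-\frac{L'}L(s)\log y=\sum_{n\le y}\frac{\Lambda(n)a(n)}{n^s}\log\frac yn+\Big(\frac{L'}L\Big)'(s)+\sum_\rho\frac{y^{\rho-s}}{(\rho-s)^2}.
\]
Here $\rho$ runs over all zeros, and a pole is counted with the opposite sign. Integrate over $\sigma\ge\sigma_0$ and take real parts. The trivial zeros and a possible pole contribute $o(1)$, so
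\begin{align*}
\log|L(s_0)|={}&\re\sum_{2\le n\le y}\frac{\Lambda(n)a(n)}{n^{s_0}\log n}\,\frac{\log(y/n)}{\log y}\\
&+O\Big(1+\frac{|\re(L'/L)(s_0)|}{\log T}+\frac1{(\log T)^2}\sum_\gamma\frac1{|\frac12+i\gamma-s_0|^2}\Big).
\end{align*}
By the first paragraph, the error is bounded in $L^1$. By \eqref{eq:MV}, \eqref{eq:orth} and (D), the Dirichlet polynomial differs from $\sum_{p\le T_0}a(p)p^{-1/2-it}$ by a quantity of mean square
\[
\ll1+\sum_{p\le T_0}\frac{|a(p)|^2}p\Big(\frac{\log p}{\log T}\Big)^2+\sum_{T_0<p\le T}\frac{|a(p)|^2}p\ll\log\log\log T .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}]
Write $L_i(s)=\prod_jL(s,\pi_j)^{n_{ij}}$, with the $\pi_j$ pairwise non-isomorphic. Suppose that the number of sign changes is $o(T\log T)$ along some sequence. Pass to a subsequence as in Proposition \ref{prop:limit}.

The Gaussians $G_i=\sum_jn_{ij}Y^j$ are almost surely distinct. So for some $i$, the event $B$ that $G_i>G_k$ for all $k\ne i$ has positive probability. Put $\Xi=\sum_jn_{ij}\Xi^j$.

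Suppose that, almost surely on $B$, the count $\Xi((a,b])$ is even for all rational $a<b$. Then conditionally on $B$, the measure $\Xi/2$ is a mock-Gaussian point process with $D=3/2$ and $v=\frac14\sum_jn_{ij}^2$. But $\sum_jn_{ij}^2$ is one of $1,2,3,5,9$, so $v\ne1$. This contradicts Theorem \ref{thm:process}.

Hence there are $a<b$ and $\eta>0$ such that, with positive probability, $\Xi((a,b])$ is odd and $G_i>G_k+\eta$ for all $k\ne i$. The corresponding event at height $T$ has probability bounded away from zero along the subsequence. On that event, $Z_i$ has opposite signs at $t+2\pi a/\log T$ and $t+2\pi b/\log T$. By Lemma \ref{lem:selberg}, outside an event of probability $o(1)$, we also have
\[
|Z_i|\ge\exp\big(\tfrac\eta2\sqrt{\log\log T}\big)\,|Z_k|\qquad(k\ne i)
\]
at both points. So $\sum c_kZ_k$ changes sign between these points for a set of $t$ of measure $\gg T$. Each sign change accounts for a set of $t$ of measure $O(1/\log T)$. There are therefore $\gg T\log T$ sign changes, a contradiction.
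\end{proof}

\begin{corollary}
Let $K$ be a cubic field, and let $\mathcal C$ be an ideal class whose square is the class of the different. Assume RH for the $L$-functions of the characters of the class group of $K$. Then for all large $T$, the function
\[
\zeta_K(s,\mathcal C)=\sum_{\mathfrak a\in\mathcal C}(N\mathfrak a)^{-s},
\]
summed over integral ideals, has $\gg T\log T$ zeros on the critical line with ordinates in $[T,2T]$.
\end{corollary}

\begin{proof}
We have $\zeta_K(s,\mathcal C)=h^{-1}\sum_\chi\overline{\chi(\mathcal C)}L(s,\chi)$, where $h$ is the class number. Each $L(s,\chi)$ is an $L$-function of degree three by automorphic induction \cite{JPSS}. They all have the conductor and gamma factor of $\zeta_K$. Their completions satisfy $\xi(s,\chi)=\chi(\mathfrak d)\xi(1-s,\bar\chi)$, where $\mathfrak d$ is the different. Since $\chi(\mathfrak d)=\chi(\mathcal C)^2$, the function $\overline{\chi(\mathcal C)}\xi(\frac12+it,\chi)$ is real. Collect equal $L$-functions and discard zero coefficients. At least one term remains, and Theorem \ref{thm:comb} applies.
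\end{proof}

Such a class $\mathcal C$ exists in every cubic field, by Hecke's theorem that the class of the different is a square.

\end{document}
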